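\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\ab}{ab}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Pic}{Pic}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{re}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{co}[defi]{Corollary}

\title[Polynomial mappings and mapping class groups]{Discriminants of generic polynomial mappings and mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
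\subjclass[2020]{14F35, 14D05, 32S30, 57K20}

\begin{document}

\begin{abstract}
For $n\ge3$ we compute the fundamental group of the complement of the discriminant of a generic polynomial mapping $\C^n\to\C^{n-1}$ of large degrees. It is an explicit central extension by $\Z$ of the framed mapping class group of the fiber. We deduce that the geometric monodromy of smooth complete intersection curves of large degrees in $\PP^n$ has central kernel.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega_n(d_1,\ldots,d_m)$ be the space of polynomial mappings $F=(f_1,\ldots,f_m)\colon\C^n\to\C^m$ with $\deg f_i\le d_i$. For $m\le n$ a generic member of this space is a fibration over the complement of its discriminant $\Delta(F)$. The basic global invariants of $F$ are therefore the group $\pi_1(\C^m\setminus\Delta(F))$ and its monodromy action on the fiber.

Farnik, Jelonek and Ruas \cite{fjr} proposed to describe the topology of generic polynomial mappings. They proved transversality theorems in all dimensions and counted the cusps and nodes of $\Delta(F)$ for $n=m=2$; see \cite{fjr2,fj} for continuations. Such local data do not in general determine the group of a discriminant. For generic projections of Veronese surfaces, where the fibers are finite, the group was found by Moishezon and Teicher \cite{mt}.

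The analogous problem for the space of all smooth members of a linear system was posed by Dolgachev and Libgober \cite{dl}. For projective hypersurfaces L\"onne \cite{lonne} gave a presentation of the group, and Carlson and Toledo \cite{ct} showed that its action on homology has a large kernel. When the fibers are curves the monodromy takes values in the mapping class group. Its image was determined by Portilla Cuadrado and Salter \cite{ps} for plane curve singularities and by Banerjee and Salter \cite{bs} for complete intersections, using the framed mapping class groups of \cite{cs}. The known results on its kernel are lower bounds. Wajnryb \cite{wa} showed that it is nontrivial for the singularity $E_6$. Salter \cite{sa1} showed that it is infinite for many linear systems on surfaces, and that it contains a nonabelian free group for plane curves of high degree.

We determine the whole group for curves of codimension at least two and large degrees, and we find that the opposite behavior occurs. Let $n\ge3$ and let $F\in\Omega_n(d_1,\ldots,d_{n-1})$ be generic, with all $d_i\ge d_0(n)$. The maximal minors of $dF$ give a nowhere vanishing vector field on the fiber $\Sigma$. Let $\Gamma(\Sigma)$ be the group of mapping classes preserving this field up to homotopy. By Randal-Williams \cite{rw} its abelianization is $\Z/24$. We prove that the monodromy and the linking number with $\Delta(F)$ give an isomorphism
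$$\pi_1(\C^{n-1}\setminus\Delta(F))\ \cong\ \Gamma(\Sigma)\times_{\Z/24}\Z$$
(Theorem \ref{main}). For the set $U\subset\Omega_n(d_1,\ldots,d_{n-1})$ of equations of smooth complete intersection curves in $\PP^n$ we obtain a \emph{central} extension
$$1\to K\to\pi_1(U)\to\Gamma_r\to1,$$
where $K$ is finitely generated of rank two and $\Gamma_r$ is the $r$-spin mapping class group, which has finite index in the mapping class group of the closed curve (Theorem \ref{proj}). We do not compute the bound $d_0(n)$.

In Section \ref{secV} we reduce the problem to the versal deformation of a single homogeneous singularity. In Section \ref{secF} we prove a gluing theorem for groups acting on framed surfaces. Section \ref{secL} is the place where codimension two is essential. There we link curves with general moduli by complete intersections, and show that relations in the monodromy of a given singularity hold, up to central terms, near a more complicated one. In Section \ref{secY} we combine these results in an induction on the exponents of Fermat singularities. Sections \ref{secM} and \ref{secP} contain the two main theorems.

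\section{Generic mappings and versal deformations}\label{secV}
We fix $n\ge3$ and put $m=n-1$. For a compact connected oriented surface $S$ with nonempty boundary, $\Mod(S)$ is the mapping class group relative to $\partial S$. A \emph{framing} is a nowhere vanishing vector field. For a framed surface, $\Gamma(S)\subset\Mod(S)$ is the stabilizer of the homotopy class of the framing relative to $\partial S$. A \emph{handle} is a band glued along two boundary intervals. If $S'$ is obtained from $S$ by attaching handles, then $\Mod(S)\to\Mod(S')$ is injective, and we treat it as an inclusion.

By a \emph{singularity} we mean a germ $X\colon(\C^n,0)\to(\C^m,0)$ whose zero fiber is a curve with an isolated singular point. Let $\cD_X$ be the base of a versal deformation, for example a small ball in the space of polynomial mappings of large degree. Let $\Delta\subset\cD_X$ be the discriminant and $\pi_X=\pi_1(\cD_X\setminus\Delta)$. The following facts can be found in \cite{loo}.

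The hypersurface $\Delta$ is irreducible, and its general point is a curve with one node. So $\pi_X$ is generated by meridians, all of them conjugate, and the linking number $\lk\colon\pi_X\to\Z$ is the abelianization. The Milnor fiber $S_X$ is connected and is framed by the maximal minors of the Jacobian matrix. This gives the monodromy $\rho\colon\pi_X\to\Gamma(S_X)$.

Near any point, the pair $(\cD_X,\Delta)$ is the product of a smooth factor and the miniversal deformations of the singular points of the corresponding curve. If $X'$ is one of these singular points, we say that $X'$ \emph{occurs} in $X$. A choice of path then gives a homomorphism $\pi_{X'}\to\pi_X$, compatible with $\rho$ and $\lk$, whose image we call the \emph{local group} of the occurrence. The surface $S_X$ is obtained from $S_{X'}$ by attaching handles. Local groups of different singular points of one curve commute.

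\begin{re}\label{node}
Let $\cK$ be a compact family of curves in $\cD_X$ with a continuously varying marked node. Near each member the node splits off a factor $\C^*$ of $\cD_X\setminus\Delta$. Hence a loop in $\cD_X\setminus\Delta$ which follows a loop in $\cK$ closely enough commutes with the meridian of the marked node.
\end{re}

We use two general results.

\smallskip
\noindent\textbf{Nori's lemma} (\cite[Lemma 1.5]{nori}). \emph{Let $E\to B$ be a smooth morphism of smooth connected varieties with connected general fiber $\Phi$. If the complement of its image has codimension at least $2$, then $\pi_1(\Phi)\to\pi_1(E)\to\pi_1(B)\to1$ is exact.}

\smallskip
\noindent\textbf{The local Lefschetz theorem} (\cite{hl}, \cite[Part II, 1.3]{gm}). \emph{Let $\Delta\subset(\C^M,0)$ be a hypersurface, $L$ any linear subspace of dimension $q$, $\mathbb S$ a small sphere about $0$, and $L'$ a sufficiently thin neighborhood of $L$. Then the pair $(\mathbb S\setminus\Delta,(\mathbb S\cap L')\setminus\Delta)$ is $(q-1)$-connected.}

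\smallskip
Assume that all $d_i\ge12$. For a homogeneous singularity $Y$ of degrees $d_1,\ldots,d_m$, let $V_Y$ be the affine space of mappings with leading part $Y$. We write $\Delta\subset V_Y$ for the irreducible hypersurface of mappings with singular zero fiber, and put $G_Y=\pi_1(V_Y\setminus\Delta)$. Rescaling of $\C^n$ contracts $V_Y$ to $Y$ and preserves $\Delta$. Thus every neighborhood of $Y$ carries $G_Y$, and $\rho$ and $\lk$ are defined on $G_Y$.

By \cite[Lemma 2.4]{fjr} the $3$-jets of $F\in V_Y$ can be prescribed at any three points. Hence there is a set $\Xi\subset V_Y$ of codimension at least $3$ such that for $F\in\Delta\setminus\Xi$ the singularity of $F$ over $0$ is a fold, a transversal double fold or a cusp. For such $F$ the deformation $F-c$, $c\in\C^m$, is versal.

\begin{lem}\label{slice}
For general $Y$ and general $F\in V_Y$ the mapping $c\mapsto F-c$ induces an isomorphism $\pi_1(\C^m\setminus\Delta(F))\to G_Y$.
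\end{lem}

\begin{proof}
Write $V_Y=V'\times\C^m$, where the second factor gives the constant terms. The reduced equation $\delta(v,c)$ of $\Delta$ is weighted homogeneous. It is monic in $c_m$, because the curve $Y=(0,\ldots,0,1)$ is smooth. Let $E\subset V'\times\C^{m-1}$ be the set over which its roots in $c_m$ are distinct, and let $E_v$ be the fiber of $E$ over $v\in V'$.

By the Zariski--van Kampen theorem, the two groups in the statement are the quotients of the free group of a punctured $c_m$-line by the monodromy relations of $\pi_1(E_v)$ and $\pi_1(E)$, respectively. If $E_v=\emptyset$, then $\delta(v,\cdot)$ has a multiple factor. The zero set of this factor has dimension $m-1$ and lies in $\Xi$. So such $v$ form a set of codimension at least $2$. By Nori's lemma $\pi_1(E_v)\to\pi_1(E)$ is onto for general $v$.
\end{proof}

\begin{lem}\label{special}
Let $Y_0$ be a homogeneous singularity of degrees $d_1,\ldots,d_m$. For every homogeneous $Y$ near $Y_0$ there is a surjection $\pi_{Y_0}\to G_Y$ compatible with $\rho$ and $\lk$.
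\end{lem}

\begin{proof}
Let $L\subset V_{Y_0}$ be a general $3$-dimensional affine subspace through $Y_0$. In a punctured neighborhood of $Y_0$ it misses $\Xi$ and is transversal to the strata of $\Delta$, so along $L$ the pair $(\cD_{Y_0},\Delta)$ is locally a product. By the local Lefschetz theorem, the local fundamental group of $L\setminus\Delta$ at $Y_0$ is $\pi_{Y_0}$. Translating a compact deformation retract of this local complement by $Y-Y_0$ gives the homomorphism.

Take a small Weierstrass polydisc for $\Delta\subset\cD_{Y_0}$ whose distinguished direction lies in $L$. Choose a disc in $L$ in this direction which is transversal to $\Delta$. Its translate is still transversal, so it carries the fundamental group of the part of $V_Y\setminus\Delta$ inside the polydisc. The polydisc is a neighborhood of $Y$, hence this group surjects onto $G_Y$.
\end{proof}

\section{Framed surfaces}\label{secF}
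We call a connected surface \emph{large} if its genus is at least $20$. We need the following results of Randal-Williams \cite[Section 1.1 and Theorem 2.9]{rw}. In genus at least $4$ the framings with given boundary values, if there are any, form exactly two orbits of the mapping class group, and attaching a framed handle induces a bijection on orbits. For $6i\le2g-8$ the group $H_i(\Gamma(S))$ is the homology of a component of $\Omega^\infty\mathbf S^{-2}$. This space has $\pi_1=\pi_3^s=\Z/24$ and $\pi_2=\pi_4^s=0$. So for a large surface
\begin{equation}\label{hom}
H_1(\Gamma(S);\Z)=\Z/24,\qquad H_2(\Gamma(S);\Z)=0.
\end{equation}

The first lemma is a form of the change of coordinates principle (compare \cite{cs}).

\begin{lem}\label{cc}
Let $(R,\phi)$ be a framed surface and $N\subset R$ a connected subsurface meeting $\partial R$. Assume that $R'=\overline{R\setminus N}$ is connected of genus at least $4$ and that $R$ is obtained from $R'$ by attaching handles. We consider framings of $N$ equal to $\phi$ on $N\cap\partial R$, up to homotopy relative to this set. Then:
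\begin{enumerate}
\item every such framing is $f^*\phi|_N$ for some $f\in\Mod(R)$,
\item if $f^*\phi|_N\simeq\phi|_N$, then $f$ agrees on $N$ with an element of $\Gamma(R)$,
\item an element of $\Gamma(R)$ which is the identity on $N$ lies in $\Gamma(R')$.
\end{enumerate}
\end{lem}

\begin{proof}
A framing of $N$ extends over $R'$ with the given values on $\partial R$, because $R'$ is connected and the total obstruction is the same as for $\phi$. The extensions give both orbits on $R$, which proves (1). In (2) we may assume that $f^*\phi=\phi$ on $N$. The two framings are in the same orbit on $R$, hence on $R'$, so $f$ can be corrected by an element of $\Mod(R')$. Part (3) follows from the injectivity of $H^1(R,N\cup\partial R)\to H^1(R,\partial R)$.
\end{proof}

Let $R$ be large and let $I,J\subset\partial R$ be disjoint intervals. A \emph{double-tethered curve} is a simple closed curve together with an arc from $I$ to $J$ crossing it once. Isotopy classes of systems of disjoint double-tethered curves with connected complement are the simplices of a complex. By Hatcher and Vogtmann \cite[Proposition 5.2]{hv} this complex is $(g-3)/2$-connected, also when $I$ and $J$ are finite unions of intervals.

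Let $\cP(R)$ be the poset of simplices with $6$, $7$ or $8$ vertices. For $\sigma\in\cP(R)$ let $N(\sigma)$ be a regular neighborhood of $I\cup J\cup\sigma$, and let $R_\sigma$ be its complement. If $\sigma$ has $k$ vertices, then $R_\sigma$ has genus $g-k$. The intersection numbers of the curves with differences of the arcs show that $N(\sigma)$ has genus at least $k-1$.

Fix a nonseparating arc $\beta_0$ from $I$ to $J$. An arc is \emph{good} if it is nonseparating and has the same ends and the same winding number as $\beta_0$. By Lemma \ref{cc}(2) the isotopy classes of good arcs form one $\Gamma(R)$-orbit. Let $E(\sigma)$ be the set of those which are represented by a nonseparating arc of $N(\sigma)$. It is nonempty by Lemma \ref{cc}(1) applied to the surface $N(\sigma)$, and it increases with $\sigma$.

\begin{lem}\label{poset}
\begin{enumerate}
\item The poset $\cP(R)$ is connected and simply connected.
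\item Let $R$ be obtained from a large surface $B$ by attaching handles away from $I,J\subset\partial B$. Then every $\Gamma(R)$-orbit in $\cP(R)$ meets $\cP(B)$. If $f\in\Gamma(R)$ and $\sigma,f\sigma\in\cP(B)$, then $f$ agrees on $N(\sigma)$ with an element of $\Gamma(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We recover the poset of all simplices from $\cP(R)$ by adding first the simplices with $9,10,\ldots$ vertices and then those with $5,4,\ldots,1$ vertices. A step of the first kind cones off a skeleton of dimension at least $2$ of a simplex. A step of the second kind cones off a link, which is the Hatcher--Vogtmann complex of a surface of genus at least $15$. All these spaces are simply connected, so $\pi_0$ and $\pi_1$ do not change.

(2) The surface $N(\sigma)$ is determined by the orders in which the arcs meet $I$ and $J$, and any such orders can be realized in $B$. By Lemma \ref{cc}(1) the framing of $N(\sigma)$ can be realized as well. By the classification of surfaces, a diffeomorphism between two such neighborhoods which fixes $I\cup J$ extends to the ambient surface. Both assertions now follow from Lemma \ref{cc}(2), applied to $R$ and to $B$, respectively.
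\end{proof}

The next lemma is a variant of the stabilization principle of \cite{cs}.

\begin{lem}\label{gen}
Let $R_1$ and $R_2$ be obtained from a large surface $R_0$ by attaching two disjoint collections of handles, and let $R=R_1\cup R_2$ be framed. Then $\Gamma(R)$ is generated by $\Gamma(R_1)$ and $\Gamma(R_2)$.
\end{lem}

\begin{proof}
By induction we may assume that $R_2$ has only one extra handle. Let $\beta_0$ be its cocore, with $I$ and $J$ on the two sides of the handle. The stabilizer of $\beta_0$ is $\Gamma(R_1)$. So it is enough to show that the orbit $O$ of $\beta_0$ under $\langle\Gamma(R_1),\Gamma(R_2)\rangle$ contains all good arcs.

Suppose that $\beta_0\in E(\sigma)$, and choose $f\in\Gamma(R)$ with $f\sigma\in\cP(R_2)$. Composing with an element of $\Gamma(R_2)$ we get $f\beta_0=\beta_0$, that is, $f\in\Gamma(R_1)$. Then $E(\sigma)\subset f^{-1}\Gamma(R_2)\beta_0\subset O$. It follows that every $E(\sigma)$ which meets $O$ is contained in $O$. The sets $E(\sigma)$ cover the set of good arcs and $\cP(R)$ is connected, so the lemma follows.
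\end{proof}

Now let a framed surface $\Sigma$ be a regular neighborhood of a graph. We identify subgraphs with their regular neighborhoods. Let $G$ be a group with homomorphisms $\rho\colon G\to\Gamma(\Sigma)$ and $\lk\colon G\to\Z$.

\begin{defi}
A subgroup $H\subset G$ is \emph{exact over} a connected subsurface $S$ if $\rho(H)=\Gamma(S)$ and $H\cap\ker\rho$ is generated by an element $z$ with $\lk(z)=24$. For a connected subsurface $T\subset S$ we put $H[T]=H\cap\rho^{-1}(\Gamma(T))$.
\end{defi}

Note that $z$ is central in $H$, and that $H[T]$ is the only subgroup of $H$ which is exact over $T$. The main result of this section is:

\begin{theo}\label{glue}
Let $A\subset S_1$ and $B\subset S_2$ be subgraphs and $S_0=S_1\cap S_2$. Assume that these five graphs, as well as $A\cap S_0$ and $B\cap S_0$, are connected and large, and that
$$A\cap B=\emptyset,\qquad S_1=A\cup S_0,\qquad S_2=S_0\cup B.$$
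Let $H_i$ be exact over $S_i$. If $H_1[S_0]=H_2[S_0]$ and $H_1[A]$ commutes with $H_2[B]$, then $H=\langle H_1,H_2\rangle$ is exact over $S=S_1\cup S_2$.
\end{theo}

\begin{proof}
We can add the edges of $B\setminus S_0$ one at a time, keeping the part of $B$ already constructed connected. The hypotheses hold at each step. So assume that $B$ is $B\cap S_0$ with one handle, and let $\beta_0$ be its cocore.

By Lemma \ref{gen}, $\rho(H)=\Gamma(S)$. The groups $H_1$ and $H_2$ have the same element $z$, and we divide all groups by it. Now $\rho$ is injective on $H_1$ and on $H_2$, and we must show that $K=H\cap\ker\rho$ is trivial. The mapping $gH_1\mapsto g\beta_0$ makes $H/H_1$ a principal $K$-bundle over the set of good arcs of $S$. We construct an invariant trivialization.

For $\sigma\in\cP(B)$ put $L_\sigma=\langle H_1[A],H_2[(S_2)_\sigma]\rangle$. By Lemma \ref{gen} we have $\rho(L_\sigma)=\Gamma(S_\sigma)$. We claim that
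\begin{equation}\label{fix}
L_\sigma\text{ fixes the coset }hH_1\text{ if }h\in H_2[B]\text{ and }h\beta_0\in E(\sigma).
\end{equation}
Indeed, elements of $H_1[A]$ commute with $h$. If $v\in H_2[(S_2)_\sigma]$, then $h^{-1}vh\in H_2$ fixes $\beta_0$, so it lies in $H_2[S_0]\subset H_1$.

Call $g\in H$ a \emph{chart} for $\sigma\in\cP(S)$ if $g^{-1}\sigma\in\cP(B)$. Charts exist by Lemma \ref{poset}. A chart defines a section of the bundle over $E(\sigma)$:
$$s_g(\beta)=ghH_1,\quad\text{where }h\in H_2[B]\text{ and }gh\beta_0=\beta.$$
The section does not depend on the choice of $h$, and it does not change if $g$ is multiplied on the right by an element of $H_2[B]$.

Let $g'$ be another chart and $\sigma'=g^{-1}\sigma$. By Lemma \ref{poset}(2), after such a multiplication $\rho(g^{-1}g')$ is the identity on $N(\sigma')$. By Lemma \ref{cc}(3) we get $g^{-1}g'\in KL_{\sigma'}$, and then (\ref{fix}) gives $s_{g'}\in Ks_g$. So the sections defined by charts form a single free $K$-orbit. A chart for $\sigma$ is also a chart for its faces, hence these orbits form a covering space of $\cP(S)$.

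By Lemma \ref{poset}(1) this covering is trivial. Thus $K$ acts freely and transitively on the set of its sheets, and this action extends to $H$. Since $\cP(B)$ is connected, there is a sheet $s$ which is given by the chart $g=1$ on all of $\cP(B)$. It is fixed by $H_2[B]$. By (\ref{fix}) it is also fixed by $L_\sigma$ for any $\sigma\in\cP(B)$. By Lemma \ref{gen} these two groups generate $H$. Hence $H$ fixes $s$, and $K=1$.
\end{proof}

\section{Linked curves}\label{secL}
In this section $X$ is a fixed singularity and $K_X$ is the kernel of $\rho\colon\pi_X\to\Gamma(S_X)$. We place $X$ on a curve which deforms to all smooth curves of its genus, and we complete these curves to complete intersections.

We begin with a version for punctured curves of a theorem of Dolgachev--Libgober and Shimada \cite{dl,sh}. Shimada's methods were used in a similar way for strata of differentials in \cite{sa2}. We write $\Conf_k$ for the space of $k$-element subsets.

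\begin{lem}\label{div}
Let $\overline C$ be a smooth projective curve of genus $h$, let $C=\overline C\setminus\{q\}$ and $k\ge2h+6$. For every fiber $\Phi_y$ of $\Conf_k(C)\to\Pic^k(\overline C)$ the homomorphism $\pi_1(\Phi_y)\to\pi_1(\Conf_k(C))$ is injective.
\end{lem}

\begin{proof}
The fiber $\Phi_y$ is the complement of a hypersurface in the linear system $|y|$. Stratify divisors by their multiplicities, recording separately the multiplicity of $q$. Divisors of degree at most $6$ impose independent conditions on $|y|$. So for every $y$ a general plane in $|y|$ misses the strata of codimension at least $3$ and is transversal to the others. Such planes cut the hypersurfaces in an equisingular family of curves. By Zariski's hyperplane section theorem, each of these plane sections of $\Phi_y$ has the same fundamental group as $\Phi_y$.

Thus over a small convex set $O\subset\Pic^k(\overline C)$ our submersion contains a trivial subbundle which induces an isomorphism on $\pi_1$ of every fiber. Loops and homotopies in a fiber can be moved to nearby fibers. Hence the universal coverings of the fibers, based at a section of the subbundle, form a covering space of the preimage of $O$. So for every $y\in O$ the inclusion of $\Phi_y$ into this preimage is injective on $\pi_1$. It is also surjective, since the fibers are connected.

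Pull the submersion back to the universal covering $\C^h$ of $\Pic^k(\overline C)$ and divide $\C^h$ into small cubes. By van Kampen's theorem $\pi_1(\Phi_y)$ is the fundamental group of the pullback, which is a covering of $\Conf_k(C)$.
\end{proof}

Choose an integral projective curve $\overline C_0$ of arithmetic genus $h\ge2$ whose only singular point is isomorphic to $X$. Choose pairwise coprime integers $h\ll a_1,a_2\ll a_3,\ldots,a_n$ and put $a=a_1\cdots a_n$. We compactify $\C^n$ to the weighted projective space $\PP=\PP(1,a_1,\ldots,a_n)$, which has only isolated singular points. Let $L_\infty$ be the divisor at infinity and $q=(0:1:\cdots:1)$.

Let $\cH$ be the space of integral locally complete intersection curves $\overline C\subset\PP$ of arithmetic genus $h$ with $\overline C\cap L_\infty=\{q\}$ as a scheme. We write $C=\overline C\setminus\{q\}$. Equivalently, a point of $\cH$ is an abstract curve with a nonzero tangent vector at a smooth point $q$, together with functions $x_1,\ldots,x_n$ embedding $C$, where $x_i$ has at $q$ a pole of order $a_i$ with leading coefficient $1$.

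Since the $a_i$ are large, the functions extend to all deformations of the curve. So $\cH$ is smooth and is versal for the singular points of each of its members. The curves with one node form an irreducible divisor in $\cH$. As $n\ge3$, general functions embed $\overline C_0$, so we may regard $\overline C_0$ as a point of $\cH$.

Choose multiples $D_1=\cdots=D_{m-1}\ll D_m$ of $a$. We take them so large that Serre's vanishing and global generation theorems apply, uniformly on $\cH$, to the ideal sheaves used below. Let $Y$ consist of general weighted forms in $x_1,\ldots,x_n$ of degrees $D_i$ which vanish at $q$. By Bertini's theorem $Y$ is a singularity. Its first $m-1$ components define a smooth curve in $L_\infty$ which misses the singular points of $\PP$.

Consider the pairs $(C,F)$, where $\overline C\in\cH$ and $F=(f_1,\ldots,f_m)$ has weighted leading part $Y$ and vanishes on $C$. They form an affine bundle over $\cH$. The determinant of $dF$ on the normal bundle of $\overline C$ is nonzero at $q$. Its zeros form a divisor $Z\subset C$ of a fixed large degree $k$. We define open subsets of this bundle:
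\begin{itemize}
\item $\cB^*$ is the set where $Z$ consists of $k$ distinct smooth points of $C$,
\item $W^*\subset\cB^*$ is the set where $F^{-1}(0)$ is smooth outside $C$,
\item $\cB\subset\cB^*$ and $W\subset W^*$ are the sets where $C$ is smooth.
\end{itemize}
For $(C,F)\in\cB^*$ we have $F^{-1}(0)=C\cup C'$, where $C$ and $C'$ meet in nodes at the points of $Z$. By Bertini's theorem $W^*$ maps onto $\cH$.

Let $\cM$ be the moduli space of smooth curves of genus $h$ with a nonzero tangent vector. It is an aspherical smooth variety. Let $\cM_k\to\cM$ be the bundle with fiber $\Conf_k(C)$, so that $\pi_1(\cM_k)$ is the mapping class group of $(C,Z)$.

\begin{lem}\label{central}
The kernel of $\pi_1(\cB)\to\pi_1(\cM_k)$ is central.
\end{lem}

\begin{proof}
Let $\cH^\circ\subset\cH$ be the set of smooth curves. We first show that the kernel of $\pi_1(\cH^\circ)\to\pi_1(\cM)$ is central. Forgetting $x_3,\ldots,x_n$ maps $\cH^\circ$ to an affine bundle over $\cM$. This map is onto, because $(x_1,x_2)$ is birational onto a plane curve and $a_3\gg a_1,a_2$. For general $(x_1,x_2)$ the affine plane curve has only nodes, and the fiber consists of all $(x_3,\ldots,x_n)$ which separate the branches at each node. These conditions are linearly independent.

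So the fiber is simply connected if $n\ge4$. If $n=3$ its group is free abelian, with one generator for each node. By Nori's lemma this group maps onto the kernel, and conjugation permutes the images of the generators. The triples $(x_1,x_2,\text{node})$ on a fixed curve form an irreducible variety. Hence loops with the abstract curve fixed, which lie in the kernel, permute the generators transitively. The kernel is abelian, so all generators have the same image, and it is central.

Next let $\cA\to\cH^\circ$ be the affine bundle of tuples $(C,f_1,\ldots,f_{m-1})$. Matrices of size $(m-1)\times m$ drop rank in codimension $2$. So outside a subset of $\cA$ of codimension $2$ the form $df_1\wedge\cdots\wedge df_{m-1}$ has only simple zeros along $C$, and then a general $f_m$ gives a point of $\cB$. Thus Nori's lemma applies to $\cB\to\cA$.

At a general point of $\cA$ this form has no zeros. Since $D_m\gg D_1$, the affine map $f_m\mapsto\det dF$ is then onto the space of all sections of the determinant line bundle with a prescribed value at $q$. So the general fiber of $\cB\to\cA$ is an affine bundle over some $\Phi_y$.

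Let $\gamma$ be in the kernel of $\pi_1(\cB)\to\pi_1(\cM_k)$ and $g\in\pi_1(\cB)$. The commutator $[\gamma,g]$ is trivial in $\pi_1(\cH^\circ)=\pi_1(\cA)$, so it comes from $\pi_1(\Phi_y)$. It is trivial in $\pi_1(\cM_k)$ as well. By Lemma \ref{div} and the asphericity of $\cM$, the group $\pi_1(\Phi_y)$ injects into $\pi_1(\cM_k)$. Hence $[\gamma,g]=1$.
\end{proof}

Weighted rescaling moves any compact family of our mappings $F$ into $\cD_Y$. For $(C,F)\in W$ the curve $F^{-1}(0)$ has exactly $k$ singular points, all nodes. Smoothing them gives a bundle of $k$-dimensional tori $\widetilde W\to W$ and a homomorphism
$$\theta\colon\pi_1(\widetilde W)\to\pi_Y.$$
At a point of $W^*$ where $C$ has one node, the product structure of $\cD_Y$ gives a loop in $\widetilde W$ which $\theta$ maps to the meridian of that node. We call the resulting elements of $\pi_1(\widetilde W)$ \emph{inner meridians}. They are all conjugate, because such points form a connected set. The next lemma says that the residual curve $C'$ does not interfere with them.

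\begin{lem}\label{outer}
Let $N$ be the kernel of $\pi_1(\widetilde W)\to\pi_1(\cB)$. Then $\theta(N)$ commutes with $\theta(\mu)$ for every inner meridian $\mu$.
\end{lem}

\begin{proof}
As $N$ is normal, it is enough to treat one inner meridian.

\emph{Step 1: generators of $N$.} Consider the triples $b=(C,F,u)$, where $(C,F)\in\cB^*$ and $u\in H^0(\PP,\mathcal I_{\overline C}^2(D_m-a))$. They form a vector bundle over $\cB^*$. Put
$$F_\tau=(f_1,\ldots,f_{m-1},f_m+\tau u).$$
The divisor $Z$ and the germs of $F_\tau^{-1}(0)$ at the singular points of $C$ do not depend on $\tau\in\C$. The space $W'=\{(b,\tau):(C,F_\tau)\in W\}$ is a vector bundle over $W$.

Project $W'$ to the space of triples with $C$ smooth. The fiber is nonempty if $(C,F)\in W$. By Bertini's theorem it is also nonempty for any $(C,F)\in\cB$ and general $u$. So the empty fibers occur in codimension at least $2$. By Nori's lemma, $N$ is generated by the lifts to $\widetilde W$ of the loops in the fiber $\{\tau:(C,F_\tau)\in W\}$ over a general $b$.

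\emph{Step 2: a special triple.} We take $b$ close to the following triple $b_0$. The curve $C$ has one node $p$, and $F,u$ are general subject to the condition $df_1(p)=0$.

Let $\overline M\subset\PP$ be the surface $f_1=\cdots=f_{m-1}=0$. By Bertini's theorem it is smooth away from $p$, and the function $\varphi=u/f_m$ on $\overline M$ has divisor
$$\overline C+\overline{C''}+a\,(L_\infty\cap\overline M)-\overline{C'}.$$
Here $C'$ and $C''$ miss $p$, and away from $p$ the support has simple normal crossings. Outside a small ball about $p$ all this remains true, with the same multiplicities, for $b$ near $b_0$. There the logarithmic form $d\varphi/\varphi$ has nonzero residues, so it has no zeros in a fixed neighborhood of the divisor. Hence the nonzero critical values of $\varphi$ taken outside the ball are bounded away from $0$.

The residual curve of $F_\tau$ is the closure of $\{\varphi=s\}$, where $s=-1/\tau$. At the base points of the pencil it is smooth, since $\overline{C'}$ is reduced and transversal to the zero divisor. We conclude that for small $s\ne0$ and $b$ near $b_0$ it can be singular only inside the ball.

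\emph{Step 3: the local model.} In the ball $F$ generates the ideal of $C$. So $u\equiv wf_m^2$ modulo $f_1,\ldots,f_{m-1}$, where $w$ is a unit. The mapping $(f_1,\ldots,f_{m-1},wf_m)$ is a fold. Its fiber over $0$ is $C$, and its fiber over $(0,\ldots,0,s)$ is the residual curve of $F_\tau$. Let $\delta_b=0$ be its smooth discriminant, and write
$$\delta_b(0,\ldots,0,s)=\alpha(b)+s\,\varepsilon(b,s).$$
By versality $\alpha$ is a submersion, and $\alpha=0$ exactly when $C$ has a node.

For $b$ with the same curve $C$ as $b_0$, the number $\varepsilon(b,0)$ is, up to a unit, the coefficient of $df_m(p)$ in the linear relation between $df_1(p),\ldots,df_m(p)$. It vanishes at $b_0$, because $df_1(p)=0$ and $m\ge2$. Take $\tilde f$ of degree less than $D_1$ which vanishes on $C$ and has $d\tilde f(p)=df_m(p)$. Replacing $f_1$ by $f_1+\lambda\tilde f$ changes the coefficient to $-\lambda$. Therefore $\alpha,\varepsilon,s$ are part of a coordinate system centered at $(b_0,0)$.

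In a small polydisc in these coordinates the set $W'$ is given by
$$\alpha\,s\,(\alpha+s\varepsilon)\ne0.$$
The three factors are weighted homogeneous and identify the corresponding subset of $\C^3$ with $(\C^*)^3$. So the fundamental group of the part of $W'$ in the polydisc is carried by a torus on which $|s|=1/R$ and $|\varepsilon|=\varepsilon_0$ are fixed and $|\alpha|$ is as small as we like.

\emph{Step 4: conclusion.} Let $\cK$ be the union of $\{b_0\}\times\{|\tau|\le R\}$ and the subset $\{\alpha=0,\ |s|=1/R\}$ of the closed polydisc. This is a compact family of curves with a marked node. The fundamental group of the fiber over $b$, based at $\tau=R$, is generated by loops in $|\tau|\le R$ and loops in $|\tau|\ge R$. If $b$ is close enough to $b_0$, the former are close to $\cK$. By Step 3 the latter are homotopic in $W'$ to loops close to $\cK$. By Remark \ref{node} the images of all their lifts commute with the meridian of the marked node.
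\end{proof}

The two lemmas combine as follows.

\begin{theo}\label{link}
For every singularity $X$ there are a singularity $Y$ and an occurrence of $X$ in $Y$ such that the images of $[K_X,\pi_X]$ and $\pi_X$ in $\pi_Y$ commute.
\end{theo}

\begin{proof}
Take $(C_0,F_0)\in W^*$. Near this point $W^*$ is versal for $X$, and $\cD_Y$ is the product of a versal deformation of $X$ with the deformations of the $k$ nodes. This gives an occurrence of $X$ in $Y$ for which $\pi_X\to\pi_Y$ factors through $\pi_1(\widetilde W)$, with meridians going to inner meridians. Elements of $K_X$ have trivial monodromy on $(C,Z)$. So by Lemma \ref{central} the group $[K_X,\pi_X]$ maps into $N$, and we apply Lemma \ref{outer}.
\end{proof}

\section{Fermat singularities}\label{secY}
\begin{defi}
A \emph{Fermat singularity} is a curve
$$x_i^{l_i}=t^{k_i},\qquad i=1,\ldots,j,$$
in a coordinate subspace $\C^{j+1}\subset\C^n$, where $1\le j\le m$ and all exponents $l_i,k_i$ are at least $10$.
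\end{defi}

The plane singularity $x^{10}=t^{10}$ occurs in each of them, so their Milnor fibers are large. We put $Y_0=(x_i^{d_i}-t^{d_i})_{i=1}^m$ and $G=\pi_{Y_0}$.

By \cite[Theorem A]{ps}, we have $\rho(\pi_X)=\Gamma(S_X)$ for every plane curve singularity $X$ whose Milnor fiber has genus at least $5$ and which is not of type $A$ or $D$. We extend this as follows.

\begin{lem}\label{onto}
If $X$ is a Fermat singularity, then $\rho(\pi_X)=\Gamma(S_X)$.
\end{lem}

\begin{proof}
We use induction on $j$; the case $j=1$ is the theorem just quoted. Smooth $X$ to $x_i^{l_i}=p_i(t)$, where the $p_i$ have disjoint sets $T_i$ of $k_i$ simple roots, and all roots lie on distinct rays from $0$. The Milnor fiber is a regular neighborhood of the preimage of the star joining $0$ to the roots. The points over $0$ are indexed by $\nu\in\prod_i\{1,\ldots,l_i\}$. If we shrink some legs of the star to $0$, we get singular points whose Milnor fibers are the components of the preimage of these legs.

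Let $j=2$ and choose $t_i\in T_i$. The legs $T_1\cup\{t_2\}$ and the legs $T_2\cup\{t_1\}$ give the plane singularities $x_1^{l_1}=x_2^{k_1l_2}$ and $x_2^{l_2}=x_1^{k_2l_1}$. The two subgraphs cover the whole graph. They intersect in the Milnor fiber of $x_1^{l_1}=x_2^{l_2}$, which is connected and large. So Lemma \ref{gen} applies.

Let $j\ge3$. The preimage of all legs other than $T_i$ has components $R_i^s$, where $s$ is the value of $\nu_i$. They are Milnor fibers of Fermat singularities with $j-1$ equations. Start with $R_1^1$, add the graphs $R_2^s$ one by one, and then add the graphs $R_3^s$. The union is the whole graph.

The graph $R_2^s$ meets the previous union in the Milnor fiber given by the equations $3,\ldots,j$. The graph $R_3^s$ meets the previous union in a subgraph which contains all its edges except those over $T_2$ with $\nu_1\neq1$. Both intersections are connected and large, so Lemma \ref{gen} applies at each step.
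\end{proof}

\begin{lem}\label{base}
There is a number $d_0(n)\ge12$ such that the following holds if all $d_i\ge d_0(n)$. If $X$ is a Fermat singularity with all exponents at most $21$, then the local group $H\subset G$ of every occurrence of $X$ in $Y_0$ is exact over $S_X$.
\end{lem}

\begin{proof}
There are finitely many such $X$. For each of them take $Y$ from Theorem \ref{link}. Let $\kappa$ be such that all these $X$ and $Y$ are $\kappa$-determined for contact equivalence, and take $d_0>\kappa$.

The map sending $(F,x)$ to the $\kappa$-jet of $F$ at $x$ is a submersion and sends $(Y_0,0)$ to the zero jet. A contact orbit is connected and invariant under scalars, so it meets every ball about the zero jet in a nonempty connected set. Hence $Y$ occurs in $Y_0$, and all occurrences of $X$ in $Y_0$ have conjugate local groups. So we may assume that $\pi_X\to G$ factors through the homomorphism of Theorem \ref{link}. The group $K=H\cap\ker\rho$ is the image of $K_X$. Consequently $[K,H]$ is central in $H$.

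By Lemma \ref{onto} we have $H/K=\Gamma(S_X)$. Also $\lk$ is the abelianization of $H$. By (\ref{hom}) the five-term exact sequence reads
$$0\to K/[K,H]\xrightarrow{\ \lk\ }\Z\to\Z/24\to0.$$
So $K=\langle z\rangle[K,H]$ for any $z\in K$ with $\lk(z)=24$. Since $[K,H]$ is central, $g\mapsto[z,g]$ is a homomorphism from $H$ onto $[K,H]$.

Some deformation of $X$ has both a node and a singular point $X'$ of type $x^{10}=t^8$. The Milnor fiber of $X'$ is large. By \cite{ps} and (\ref{hom}), the group $K_{X'}$ contains an element of linking number $24$, and we take $z$ to be its image. Then $z$ commutes with the meridian of the node. This meridian normally generates $H$, so the homomorphism $g\mapsto[z,g]$ is trivial. Hence $K=\langle z\rangle$.
\end{proof}

We can now remove the bound on the exponents.

\begin{theo}\label{fermat}
If all $d_i\ge d_0(n)$, then the local group of every occurrence of a Fermat singularity $X$ in $Y_0$ is exact over $S_X$. In particular $G$ is exact over $S_{Y_0}$.
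\end{theo}

\begin{proof}
We use induction on the sum of the exponents. By Lemma \ref{base} we may assume that the first equation of $X$ contains a power $w^e$ with $e\ge22$, where $w=x_1$ or $w=t$. Replace this power by a monic polynomial $P(w)$ of degree $e$ with small roots. The resulting curves $X_P$ form a linear subspace $\Lambda$ of $\cD_X$.

If $w=x_1$, the singular points of $X_P$ lie over the roots of $P$, and they have the equations of $X$ with $e$ replaced by the multiplicity of the root. If $w=t$, the same holds over $t=0$. In this case over a nonzero root of multiplicity $e'\ge2$ there are $l_2\cdots l_j$ plane singularities $x^{l_1}=t^{e'}$. So the analytic types are constant on the strata of $\Lambda$ defined by the multiplicities of the roots, where for $w=t$ the multiplicity of $0$ is recorded separately.

\emph{Step 1: subgroups and subgraphs.} Consider the chamber of polynomials with real roots $0\le\xi_1\le\cdots\le\xi_e$. If $w=t$ we add the point $\xi_0=0$ to the list. Let $o\in\{0,1\}$ be the first index.

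Add to the equations the constants $\sqrt{-1}\,\eta,\eta^{M_2},\ldots,\eta^{M_j}$, where $1\ll M_2\ll\cdots\ll M_j$ and $\eta>0$ is small. The critical values of $P$ are real, so each equation now defines a smooth plane curve. The branch points of these plane curves over the $t$-line have different absolute values. Hence the whole curve is smooth. We obtain a contractible family in $\cD_X\setminus\Delta$ with the closed chamber in its closure, and we use it as the base point.

For an interval $I$ of indices, let the points $\xi_i$, $i\in I$, collide. Let $H_I\subset\pi_X$ be generated by the local groups of the singular points over the point of collision. These groups increase with $I$, and they commute for disjoint intervals.

When the $\xi_i$ are distinct and $\eta$ is small, the branch points of the function $w$ on the smooth curve are close to the $\xi_i$. Join them to the corresponding $\xi_i$ by short legs. Let $S_I$ be the preimage of the tree formed by the real segment spanned by $\xi_i$, $i\in I$, and the legs attached to it. The components of $S_I$ are the Milnor fibers of the singular points above, and $S_{[o,e]}$ is $S_X$.

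\emph{Step 2: the groups $H_{[o,e-1]}$ and $H_{[e-20,e]}$ generate $\pi_X$.} Consider the covering of $\cD_X\setminus\Delta$ given by the subgroup which they generate. By a section at $P$ we mean a section of this covering over the complement of $\Delta$ in a small ball about $X_P$. The pair $(\cD_X,\Delta)$ is locally a product along each stratum of $\Lambda$, so sections can be continued along the strata.

The base point gives a section at interior points of the chamber and at general points of the walls $\xi_i=\xi_{i+1}$, because the local groups at these points lie in our subgroup. The fundamental group of the open stratum is the braid group of a disc or of a punctured disc, and it is generated by small loops about the walls. So our section extends over the open stratum. It also extends over the strata of codimension one, since each of them is connected and contains a wall.

A general $2$-dimensional subspace of $\Lambda$ meets no other strata in a punctured neighborhood of the origin. Thus the covering has a section over the complement of $\Delta$ in a neighborhood of the link of this subspace. By the local Lefschetz theorem the covering has degree one.

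\emph{Step 3: gluing.} Put
$$S_1=S_{[o,e-1]},\quad S_2=S_{[e-20,e]},\quad A=S_{[o,e-11]},\quad B=S_{[e-10,e]}.$$
Then $S_0=S_{[e-20,e-1]}$, and the graphs $A\cap S_0$ and $B\cap S_0$ correspond to intervals of $10$ roots. Every component of these seven graphs is the Milnor fiber of a Fermat singularity with smaller sum of exponents. By induction its local group in $G$ is exact over it. If $w=x_1$, all these graphs are connected, and Theorem \ref{glue} together with Step 2 finishes the proof.

If $w=t$, then $S_1$ and $A$ are connected, while $S_2$, $S_0$, $B$ have components $S_2^s$, $S_0^s$, $B^s$ for $s=1,\ldots,l_2\cdots l_j$. We glue the components $S_2^s$ to $S_1$ one at a time. In step $s$ we apply Theorem \ref{glue} with $B^s$ in place of $B$ and with
$$A^s=A\cup\bigcup_{i<s}S_2^i\cup\bigcup_{i>s}S_0^i$$
in place of $A$. By Lemma \ref{gen} the group over $A^s$ is generated by the groups over the pieces of this union. Each of them commutes with the group over $B^s$: for $A$ because the intervals are disjoint, and for the other pieces because they come from different singular points of one curve. So the hypotheses hold, and we conclude by Step 2 as before.
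\end{proof}

\section{The group of the discriminant}\label{secM}
Put $d=d_1\cdots d_{n-1}$ and $r=d_1+\cdots+d_{n-1}-n-1$. A smooth fiber of a generic mapping $F\in\Omega_n(d_1,\ldots,d_{n-1})$ is the interior of a framed surface $\Sigma$ of genus $1+rd/2$ with $d$ boundary components. Let $\ab\colon\Gamma(\Sigma)\to\Z/24$ be the abelianization.

\begin{theo}\label{main}
Let $n\ge3$ and $d_1,\ldots,d_{n-1}\ge d_0(n)$. For all $F$ in a Zariski open dense subset of $\Omega_n(d_1,\ldots,d_{n-1})$, the monodromy and the linking number give an isomorphism
$$(\rho,\lk)\colon\pi_1(\C^{n-1}\setminus\Delta(F))\longrightarrow\{(f,k)\in\Gamma(\Sigma)\times\Z:\ \ab(f)=k\bmod 24\}.$$
Here $\ab$ is normalized to take the value $1$ on the Dehn twist about a vanishing cycle.
\end{theo}

\begin{proof}
By Theorem \ref{fermat} the homomorphism $\rho\colon\pi_{Y_0}\to\Gamma(\Sigma)$ is onto, and its kernel is generated by an element of linking number $24$. In particular the twist about a vanishing cycle generates $\Z/24$, so the normalization is possible. It follows that $(\rho,\lk)$ maps $\pi_{Y_0}$ isomorphically onto the stated group.

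By Lemma \ref{special}, for $Y$ near $Y_0$ this isomorphism factors through a surjection $\pi_{Y_0}\to G_Y$. So the assertion holds for $G_Y$. The spaces $V_Y\setminus\Delta$, with their families of curves, are topologically locally trivial over a Zariski open set of leading parts $Y$. Hence the assertion holds for $G_Y$ with $Y$ general. It remains to apply Lemma \ref{slice}.
\end{proof}

\begin{co}\label{mer}
Two meridians of $\Delta(F)$ are equal in $\pi_1(\C^{n-1}\setminus\Delta(F))$ if and only if their vanishing cycles are isotopic. They commute if and only if the vanishing cycles can be made disjoint.
\end{co}

\begin{proof}
A meridian with vanishing cycle $c$ corresponds to the pair $(T_c,1)$, where $T_c$ is the Dehn twist.
\end{proof}

\begin{re}
For $n=3$ the discriminant $\Delta(F)$ is an irreducible plane curve with only cusps and nodes, as it is for the mappings of the plane studied in \cite{fjr}. Its group embeds in $\Mod(\Sigma)\times\Z$, so it is torsion free and residually finite.
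\end{re}

\section{Projective curves}\label{secP}
Let $U\subset\Omega_n(d_1,\ldots,d_{n-1})$ be the set of mappings whose homogenized components define a smooth complete intersection curve $\overline\Sigma\subset\PP^n$. The bundle $\mathcal O(1)$ is an $r$-th root of the canonical bundle of this curve. Let $\Gamma_r$ be its stabilizer in the mapping class group of $\overline\Sigma$. By \cite[Theorem A]{bs} the monodromy maps $\pi_1(U)$ onto $\Gamma_r$.

\begin{theo}\label{proj}
Let $n\ge3$ and $d_1,\ldots,d_{n-1}\ge d_0(n)$. The kernel $K$ of $\pi_1(U)\to\Gamma_r$ is central. It is a finitely generated abelian group of rank two.
\end{theo}

\begin{proof}
Let $U'\subset U$ be the set of curves transversal to the hyperplane at infinity. Let $\rho'$ be the monodromy of $\pi_1(U')$ in the mapping class group of $\overline\Sigma$ with the set $\{q_1,\ldots,q_d\}$ of points at infinity marked.

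Apply Nori's lemma to the map $F\mapsto Y$ on $U'$ and on $U$. The second application is allowed, because a general degenerate leading part defines a scheme with one double point, and this is a hyperplane section of a smooth curve. We get that for general $Y$ the group $G_Y$ has normal image in $\pi_1(U')$ and maps onto $\pi_1(U)$. Conjugation in $\pi_1(U')$ is realized by transport of the pair $(V_Y,\Delta)$, so it permutes the images of the meridians of $G_Y$.

Let $\Theta=\rho'(\ker(\pi_1(U')\to\pi_1(U)))$. We claim that $\Theta$ contains the half twists about all arcs joining two marked points. A curve having contact of order three with the hyperplane at infinity shows that $\Theta$ contains the braid group of a disc with three marked points, say $q_1,q_2,q_3$.

The form dual to the framing has a zero of order $r$ at each $q_i$. So an arc from $q_1$ to $q_2$ has a winding number modulo $r+1$. By Lemma \ref{cc}(2), arcs with the same winding number are equivalent under $\Gamma(\Sigma)$. The twist about a curve surrounding $q_2$ and $q_3$ changes the winding number by $\pm(2r+1)$, which is a unit modulo $r+1$. Hence all winding numbers occur in our disc.

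The group $\Theta$ is normalized by $\rho'(\pi_1(U'))$. The latter group contains the image of $\Gamma(\Sigma)$ by Theorem \ref{main}. It also induces all permutations of the $q_i$, by the uniform position theorem. This proves the claim. The half twists generate the kernel of the homomorphism from the braid group of $\overline\Sigma$ to $\pi_1(\mathrm{Sym}^d\,\overline\Sigma)=H_1(\overline\Sigma)$, so $\Theta$ contains this kernel.

Represent an element of $K$ by $\gamma\in G_Y$. Then $\rho'(\gamma)$ is a braid. A braid with homology class $x$ changes the winding number of a closed curve $c$ by $\pm r\langle x,c\rangle$. Since $\gamma$ preserves the framing, we have $x=0$. So there is $\gamma'\in\pi_1(U')$ with the same image in $\pi_1(U)$ as $\gamma$ and with $\rho'(\gamma')=1$.

Conjugation by $\gamma'$ takes every meridian of $G_Y$ to a meridian with the same vanishing cycle. By Corollary \ref{mer} it is the same meridian. The meridians generate $\pi_1(U)$, so $K$ is central. It is finitely generated, because $\pi_1(U)$ is finitely generated and $\Gamma_r$ is finitely presented.

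To find the rank we argue as in \cite{sa1}. The complement of $U$ is an irreducible hypersurface, so there is an exact sequence
$$H_2(U;\Q)\to H_2(\Gamma_r;\Q)\to K\otimes\Q\to\Q\to H_1(\Gamma_r;\Q).$$
By \cite{rw2} we have $H_1(\Gamma_r;\Q)=0$, and $H^2(\Gamma_r;\Q)$ is one-dimensional, spanned by the first Chern class of the Hodge bundle. This class vanishes on $U$, because $U$ is open in an affine space and so $\Pic(U)=0$. Hence the first arrow is zero and $K$ has rank two.
\end{proof}

\end{document}
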